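\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{tem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{All closed Riemann surfaces are\\virtually classical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Riemann surface is classical if it is uniformized by a Schottky group
whose defining curves are round circles. We prove that every closed Riemann
surface of genus at least two has a classical finite unbranched cover. The
limit set of the uniformizing group can be taken to have Hausdorff dimension
less than one.
\end{abstract}

\section{Introduction}

Take $2g$ disjoint closed Jordan discs in the Riemann sphere, arranged in
pairs, and for each pair a M\"obius transformation carrying the exterior of
the first disc to the interior of the second. These transformations freely
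generate a Schottky group $G$ of genus $g$. If $\Omega_G$ is its ordinary set
then $\Omega_G/G$ is a closed Riemann surface of genus $g$, and by Koebe's
retrosection theorem every closed Riemann surface arises in this way.

The group is classical if, for some choice of generators, the discs can be
taken round, and we then call $\Omega_G/G$ classical too. Marden \cite{Ma}
proved that nonclassical groups exist and Yamamoto \cite{Y} gave an example,
while Button \cite{Bu} proved that no Fuchsian Schottky group is one of them.
A surface has many Schottky uniformizations, however, and the central question
has been whether one of them must be classical. A companion question asks for
one whose limit set has Hausdorff dimension less than one, which is the
condition for the Poincar\'e series for abelian differentials to converge
absolutely.

A surface is known to be classical if it has an anticonformal involution with
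fixed points (Koebe), or $g$ disjoint, homologically independent and
sufficiently short loops (McMullen); see \cite[Remark 5]{Hi2}, where the
general question is raised again. Two preprints announce more: \cite{Ho1}
asserts the dimension bound for all surfaces, and \cite{Hi1} asserts that
classical surfaces are dense in moduli space. We have not been able to verify
their arguments and make no use of them. Nor do we use the statement of
\cite{Ho2} that dimension less than one forces a Schottky group to be
classical, as our circles are constructed directly.

Here we answer both questions for every surface up to a finite cover. We
prove the following.

\medskip
({\bf 1})\quad Every closed Riemann surface of genus at least two has a finite
unbranched cover which is uniformized by a classical Schottky group with limit
set of dimension less than one. The bound one cannot be lowered.

\medskip
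({\bf 2})\quad Every closed hyperbolic surface has finite covers which split
along closed geodesics into two almost isometric halves. The error is
arbitrarily small and decays exponentially away from these geodesics.

\medskip
({\bf 3})\quad Button's theorem is stable under errors of this kind, with
constants independent of the genus.

\medskip
We obtain no bound on the degree of the cover, and make no claim about the
surface itself. The solution of the Ehrenpreis conjecture by Kahn and Markovic
\cite{KM} already gives covers close to symmetric surfaces. That does not
yield (1), since the closeness needed to preserve the circles depends on the
cover. The decay in (2) removes this dependence. Our proof of (2) is
independent of \cite{KM}; it uses Ratner's theorem and Bowen's method
\cite{Bo} of turning an invariant measure into a finite gluing pattern.

\section{Proof of Main Theorem}

Write $U$ for the upper half plane, $d$ for hyperbolic distance and $dA$ for
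hyperbolic area. Let $F\subset PSL(2,\R)$ be a Schottky group of genus at least
two. A \emph{gap} is a component of $\overline\R\cap\Omega_F$, and a
\emph{wall} is the geodesic joining the ends of a gap. The walls bound the
convex hull of the limit set. Let $t(z)$ be the distance from $z\in U$ to the
nearest wall. The letters $c,C$ and the symbols $\lesssim$, $\asymp$,
$O(\cdot)$ refer to absolute positive constants.

If the fixed curves of an anticonformal involution divide a surface, then
uniformizing one half produces a Fuchsian Schottky group. Our plan is to find
a cover on which such a symmetry holds up to an error concentrated near the
dividing curves, and to show that this error does not destroy the circles.

\begin{tem}\label{main}
Every closed Riemann surface $X$ of genus at least two has a finite unbranched
cover conformally equivalent to $\Omega_G/G$, where $G$ is a classical Schottky
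group whose limit set has Hausdorff dimension less than one.
\end{tem}

The two parts of the plan are proved in sections 3 and 4.

\begin{tem}[Covering Theorem]\label{cover}
Let $X$ be a closed oriented hyperbolic surface and let $\epsilon>0$. There is
a finite cover $Y$ of $X$, divided by disjoint simple closed geodesics into two
connected surfaces $S$ and $S^*$, and an orientation reversing diffeomorphism
$\sigma\colon S\to S^*$, with the following properties. Within distance $1/4$
of $\partial S$ the map $\sigma$ is reflection in $\partial S$. At distance $r$
from $\partial S$ its derivative is $(1+\epsilon e^{-4r})$--bilipschitz.
\end{tem}

\begin{tem}[Stability Theorem]\label{stable}
There are absolute constants $w,\eta>0$ with the following property. Let $F$ be
a Fuchsian Schottky group of genus at least two whose walls are at least $w$
apart. Let $f$ be a quasiconformal map of the sphere whose Beltrami coefficient
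$\mu$ is $F$--invariant, vanishes on $U$ and satisfies
\[ |\mu(\bar z)|\le \eta e^{-4t(z)}\qquad(z\in U). \]
Then $G=fFf^{-1}$ is a classical Schottky group, and its limit set has
Hausdorff dimension less than one.
\end{tem}

\begin{proof}[Proof of theorem \ref{main}]
By residual finiteness we may assume that the systole of $X$, and so of all its
covers, is as large as we need. Apply theorem \ref{cover} with $\epsilon$ small
and write the interior of $S$ conformally as $U/F$. Then $F$ is a Fuchsian
Schottky group and $\Omega_F/F$ is the double of $S$. The identity on one half
and $\sigma$ on the other give a quasiconformal map from this double to $Y$.
Its Beltrami coefficient lifts to a coefficient $\mu$ vanishing on $U$, and the
deformed group uniformizes $Y$. It remains to check the hypotheses of theorem
\ref{stable}.

The universal cover $\widetilde S$ is a convex region of the hyperbolic plane.
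Its interior is identified conformally with $U$, and its boundary geodesics
with the gaps. In $U$, the harmonic measure of a gap is a function of the signed
distance to its wall, increasing from $0$ to $1$. If two walls were less than
$w$ apart, some point would therefore give harmonic measure at least $c$ to two
boundary geodesics of $\widetilde S$. Comparing $\widetilde S$ with the half
planes that contain it, we see that this point is within $C$ of both geodesics.
An arc joining them, together with its image under $\sigma$, gives an essential
loop of bounded length in $Y$. A large systole excludes this, and for the same
reason the boundary geodesics of $\widetilde S$ are more than $1$ apart.

Let $r$ be the distance in $\widetilde S$ to the boundary. Where $r=1/4$, the
harmonic measure of the nearest boundary geodesic lies in $[c,1-c]$, because
$\widetilde S$ contains a strip of width $1$ along that geodesic and lies in a
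half plane bounded by it. Hence $t\le C$ there. By the Schwarz lemma the metric
of $U$ is at most $\coth(r/2)$ times that of $\widetilde S$. Integrating along a
shortest path to the boundary gives $t\le r+C$ whenever $r\ge1/4$. Since
$\mu(\bar z)=0$ when $r<1/4$, we have
$|\mu(\bar z)|\lesssim\epsilon e^{-4t(z)}$ everywhere, as required.
\end{proof}

The bound one is optimal, by a standard argument on uniformly perfect sets.
Suppose that the systole of $X$ exceeds $2\pi^2/\log(1+\delta)$ and that a
Schottky group with limit set $\Lambda$ uniformizes a cover of $X$. By the
Schwarz lemma no round annulus with radii in the ratio $1+\delta$ separates
$\Lambda$. So each small disc of radius $r$ centred on $\Lambda$ contains at
least $c/\delta$ discs of radius $\delta r$, centred on $\Lambda$ and $\delta r$
apart. Thus $\dim\Lambda\ge\log(c/\delta)/\log(1/\delta)$, which tends to $1$ as
$\delta\to0$.

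Both remaining proofs use the Delaunay construction \cite{BE,U}. Consider any
family of geodesics in $U$ which are at least $w$ apart, with $w$ large, and let
$t$ be the distance to their union. An open disc is \emph{empty} if it meets
none of them. If two of the geodesics are tangent to one empty disc, we call
their common perpendicular a \emph{rung}. The centres of such discs form the
Voronoi graph, whose edges lie in bisectors. At a vertex the disc is tangent to
at least three geodesics. These geodesics, and the rungs joining cyclically
consecutive ones, bound a convex right-angled polygon, the \emph{cell} of the
vertex. The rungs of a cell correspond to the Voronoi edges at its vertex, and
the cells at the two ends of an edge lie on opposite sides of its rung. For the
walls of a Fuchsian Schottky group, the cells tile the convex hull.

\begin{lem}\label{tent}
If $z$ lies on a rung joining $L$ to $L'$ then
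$t(z)\ge\min\{d(z,L),d(z,L')\}-C$.
\end{lem}

\begin{proof}
Let an empty disc with centre $o$ touch $L$ at $a$ and $L'$ at $a'$. The point
$o$ is on the bisector, whose projections to $L$ and $L'$ are short intervals
about the ends of the rung. So the rung is within bounded distance of $[a,a']$
and hence, triangles being thin, of $[o,a]\cup[o,a']$. On these two radii
$t=\min\{d(\cdot,L),d(\cdot,L')\}$, and both sides are $1$--Lipschitz.
\end{proof}

\section{Proof of Covering Theorem}

Fix a large absolute constant $w$ and a small $\tau\in(0,1)$. We may assume that
$X$ has systole at least $2w+2$. Let $\mathcal M$ be the space of pairs
$\omega=(\phi_1,\phi_2)$ of locally isometric coverings $U\to X$, where $\phi_1$
preserves orientation and $\phi_2$ reverses it. With $H=PSL(2,\R)$, this is the
quotient of $H\times H$ by a cocompact lattice, and it carries an invariant
probability measure. For $h,u\in H$ put
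\[ \omega h=(\phi_1h,\phi_2h),\qquad \omega^u=(\phi_1,\phi_2u),
\qquad\mbox{so that}\qquad \omega^uh=(\omega h)^{h^{-1}uh}. \]
Orbits will be those of the action $\omega\mapsto\omega h$.

A \emph{mirror} of $\omega$ is the axis of a reflection or glide reflection $R$,
of translation length less than $\tau$, such that $\phi_2=\phi_1R$. The basic
observation is that mirrors cannot cross. Indeed, if $R\ne R'$ are two such
isometries and $z$ is within $r$ of both axes, then $R^{-1}R'$ is a nontrivial
deck transformation of $\phi_2$ moving $z$ by at most $4r+2\tau$. So each mirror
determines its $R$, and distinct mirrors are at least $w$ apart. Write
$t_\omega$ for the distance to the mirrors of $\omega$.

\begin{lem}\label{deep}
There is a number $D>0$ such that almost every $\omega$ has mirrors and has
$t_\omega$ bounded on each component of $\{t_\omega>D\}$.
\end{lem}

\begin{proof}
Mirrors persist under small changes of $\omega$. Hence the sets
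$\{\omega:t_\omega(i)\ge D\}$ are compact, and they decrease to the set
$\mathcal E$ of pairs with no mirror. This is a closed invariant proper subset
of $\mathcal M$. Since $H$ is generated by unipotent elements, Ratner's theorem
\cite{R} says that each orbit closure is an orbit of a closed connected subgroup
of $H\times H$ containing the diagonal. The diagonal is a maximal connected
subgroup, so orbits are closed or dense, and $\mathcal E$ consists of closed
orbits.

If $\mathcal O$ is a finite union of closed orbits and $B$ is a small ball about
$1\in H$, then $(\omega,u)\mapsto\omega^u$ is a diffeomorphism from
$\mathcal O\times B$ to a neighbourhood of $\mathcal O$. We claim that each orbit
$\mathcal O\subset\mathcal E$ is open in $\mathcal E$. Otherwise there are points
$\omega_n^{u_n}\in\mathcal E$ with $\omega_n\in\mathcal O$ and $1\ne u_n\to1$. The
conjugacy class of $u_n$ is connected and unbounded, so by moving along orbits
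we can put each $u_n$ on the boundary of a fixed smaller ball. In the limit we
get $\omega^u\in\mathcal E\setminus\mathcal O$ with $\omega\in\mathcal O$ and $u$
parabolic. Its orbit is closed, yet accumulates on $\mathcal O$ because $u$ has
conjugates tending to $1$. This proves the claim, and so $\mathcal E$ is a finite
union of closed orbits, possibly empty.

Choose $D$ so that $\{\omega:t_\omega(i)\ge D\}$ lies in the neighbourhood
$\mathcal E\times B$. Let $V$ be a component of $\{t_\omega>D\}$. As $h$ ranges
over the connected set $\{h:h(i)\in V\}$, the coordinate $u\in B$ of $\omega h$
changes by conjugation, so $|\tr u|$ is constant. If $t_\omega$ is unbounded on
$V$ then $u\to1$ along a sequence, and the constant is $2$. Thus $\omega$ lies in
$\{\omega_0^u:\omega_0\in\mathcal E,\ |\tr u|=2\}$. This set contains
$\mathcal E$, and it is null as its dimension is at most $5$ while
$\dim\mathcal M=6$.
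\end{proof}

From now on we only consider $\omega$ as in the lemma. Each ray normal to a
mirror then meets the Voronoi graph, and each Voronoi edge is compact, since
otherwise $t_\omega$ would tend to infinity along a ray. Hence cells exist, and
each rung of a cell is shared with a cell on its other side. Only these rungs
are used in this section. By lemma \ref{tent} a rung stays at least
$(w-C)/2>3$ away from all mirrors but its own two.

Write the isometry $R$ of a mirror $L$ as the reflection in $L$ composed with a
translation by $\tau_L$. Fix a smooth even function $\chi$ equal to $1$ on
$[-1,1]$ and to $0$ outside $[-2,2]$. Let $T$ be the diffeomorphism of $U$ given
by $(s,v)\mapsto(s-\tau_L\chi(v),v)$ in Fermi coordinates near each mirror $L$,
and by the identity elsewhere. Within distance $1$ of $L$, the map $\phi_2T$ is
reflection in $L$ followed by $\phi_1$.

Let $\widehat P$ be the double of a cell $P$ along its mirror sides. It is a
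hyperbolic surface bounded by the doubles of the rungs. Using $\phi_1$ on $P$
and $\phi_2T$ on the other copy, we obtain an orientation preserving local
diffeomorphism
\[ \Phi_P\colon\widehat P\to X. \]
Its derivative is $(1+C\tau)$--bilipschitz, and is isometric except at distances
between $1$ and $2$ from the mirror sides. We shall glue finitely many of these
maps together.

Let $A$ be an oriented rung with length in $(n-1,n]$. By the collar lemma we can
choose widths $c_n\le1$, depending only on $n$, for which the boundary collars
of each $\widehat P$ are embedded and disjoint. Fermi coordinates, rescaled
along $A$, identify the two-sided collar of the double of $A$ with
$(\R/2\mathbb Z)\times[-c_n,c_n]$. The two copies are exchanged by
$(x,v)\mapsto(-x,v)$, and reversing $A$ corresponds to $(x,v)\mapsto(1-x,-v)$.
The formulae for $\Phi_P$ define a map $\Phi_A$ from this collar to $X$. For
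fixed $n$ these maps, taken over all $\omega$, are bounded in $C^3$. So we can
divide them into finitely many Borel classes of $C^2$--diameter less than a small
number $\delta_n$, to be chosen below.

We also give $A$ a \emph{label}. If its length is at most $2D$, the label is $0$.
Otherwise its Voronoi edge lies in a component of $\{t_\omega>D\}$, and the label
is the least integer $j$ bounding $t_\omega$ on that component. In this case $A$
has length at most $2j$. All nonzero labels on one cell agree, because the
corresponding Voronoi edges share a vertex.

The \emph{type} $\alpha$ of $A$ records $n$, the label, and the classes of the
maps belonging to $A$ and to its reverse. There are finitely many types with a
given label. Reversal gives an involution $\alpha\mapsto\bar\alpha$. For small
$\delta_n$ it has no fixed point, since the two maps have opposite derivatives at
$(1/2,0)$. The type of a cell is the cyclic list of the types of its rungs,
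oriented to have the cell on their left.

\begin{lem}\label{finite}
There is a finite nonempty list of cells, repetitions allowed, in which each
rung type $\alpha$ occurs as often as $\bar\alpha$.
\end{lem}

\begin{proof}
For random $\omega$, let $\lambda(\kappa)$ be the expected number per unit area
of Voronoi vertices whose cell has type $\kappa$. Discard the types with
$\lambda(\kappa)=0$; some remain, as there are only countably many. Let
$n(\kappa,\alpha)$ count the rungs of type $\alpha$ in $\kappa$. Because $H$ is
unimodular, an invariant rule for moving mass in $U$ preserves expected mass per
unit area (the mass transport principle \cite{BS}). Hence
$\sum_\kappa\lambda(\kappa)n(\kappa,\alpha)$ is the expected number per unit area
of midpoints of rungs of type $\alpha$. This is finite, since these rungs have
bounded length and mirrors are separated, and it is the same for $\bar\alpha$.
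If $\partial\kappa$ is the vector with coordinates
$n(\kappa,\alpha)-n(\kappa,\bar\alpha)$, we therefore have
\[ \sum_\kappa\lambda(\kappa)\,\partial\kappa=0, \]
with absolute convergence in each coordinate.

We use the following fact, a version of which appears in \cite{Bo}. The sum of a
nonempty absolutely convergent series in a finite dimensional space is a
combination of finitely many of its terms, with nonnegative coefficients that
are not all zero. Indeed, a linear functional which is nonnegative on all the
terms and zero on the sum is zero on all the terms. So the sum is in the relative
interior of the closure of the cone they generate, and hence in that cone.
Setting one term aside beforehand ensures a nonzero coefficient.

Let $v_j$ be the sum of $\lambda(\kappa)\partial\kappa$ over the cell types with
greatest label $j$, for those $j$ which occur. Its terms involve only the labels
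$0$ and $j$, so they lie in a finite dimensional space. If $j>0$ then no other
cell type involves the label $j$, so the coordinates of $v_j$ with this label
vanish. Thus all the $v_j$ lie in the finite dimensional space belonging to the
label $0$. Apply the fact to $\sum v_j=0$, and then to each $v_j$ which it selects.
We get a nontrivial nonnegative relation among finitely many $\partial\kappa$. As
these vectors are integral, there is such a relation with integer coefficients.
\end{proof}

\begin{proof}[Proof of theorem \ref{cover}]
Pair the rungs of type $\alpha$ in this list with those of type $\bar\alpha$, and
glue the surfaces $\widehat P$ accordingly, using the collar coordinates. Keep one
component $Y$. It is the double of a connected surface $S_0$ made from the cells,
and has an involution $\sigma$ exchanging its halves.

For each $\alpha$ choose one map $\Phi_\alpha=\Phi_A$ of that type, compatibly with
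reversal. On a boundary collar of type $\alpha$ in $\widehat P$, move $\Phi_P$
towards $\Phi_\alpha$ along short geodesics of $X$, using a cutoff function of $v$,
so that it equals $\Phi_\alpha$ near $v=0$. We take $\delta_n$ so small that this
changes $\Phi_P$ by less than $\tau e^{-4n}$ in $C^2$. The altered maps fit together
to give a local diffeomorphism $Y\to X$, which is a finite covering as $Y$ is closed.

Pull the metric of $X$ back to $Y$. Within distance $3$ of $\partial S_0$, the
derivative of $\sigma$ is $(1+C\tau)$--bilipschitz. Elsewhere it is isometric except
on the collars. On a collar with index $n$ it is then
$(1+C\tau e^{-4n})$--bilipschitz, and this collar lies within distance $n$ of
$\partial S_0$. So we have the required decay, with $C\tau$ in place of $\epsilon$.

Finally we straighten $\partial S_0$. It has geodesic curvature $O(\tau)$ and an
embedded collar of width $1$. Since $\Phi_P$ is isometric near the mirror sides,
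at each point of this collar the $1$--jet of $\sigma$ is within $O(\tau)$ of that of
the reflection in the geodesic tangent to $\partial S_0$ at the nearest point. A
closed curve of curvature $O(\tau)$ is $O(\tau)$--close in $C^1$ to a closed geodesic,
whatever its length. The resulting geodesics are simple and disjoint, and divide $Y$
into two surfaces $S$ and $S^*$. Replace $\sigma$ by reflection in these geodesics up to
distance $1/4$, and interpolate between distances $1/4$ and $1/2$. This changes
$\sigma$ by $O(\tau)$ in $C^1$. The new map is a local diffeomorphism homotopic to
$\sigma$, hence a diffeomorphism, and it takes $S$ to $S^*$. For small $\tau$ it has
the properties claimed.
\end{proof}

\section{Proof of Stability Theorem}

We take $w$ large and $\eta$ small; the implied constants depend on neither. If
the wall $L$ has a bounded gap $(a,a')$ then
\begin{equation}\label{cosh}
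\cosh d(z,L)=\frac{|z-a|\,|z-a'|}{(a'-a)\im z}.
\end{equation}
We also have, for $1\le\gamma\le2$,
\begin{equation}\label{sums}
\sum_Le^{-d(z,L)}\lesssim1,\qquad
\int_Ue^{-4d(u,L)-\gamma d(z,u)}\,dA(u)\lesssim e^{-\gamma d(z,L)}.
\end{equation}
The first holds because $e^{-d(z,L)}$ is at most a constant times the angle which
the gap of $L$ subtends at $z$. For the second, give $u$ Fermi coordinates $(s,v)$
about $L$, with $s=0$ at the projection of $z$. Then $dA=\cosh v\,ds\,dv$ and
$d(z,u)\ge d(z,L)+|s|-|v|-\log4$.

For $z=x+iy\in U$ put
\[ p=f''/f',\qquad \mathcal Sf=p'-\tfrac12p^2,\qquad \beta=y^2|\mathcal Sf|. \]
The function $\beta$ is invariant under isometric changes of coordinate in $U$ and
M\"obius changes in the target. Suppose that $f(\infty)=\infty$, and let $f_\lambda$
be a normalized solution for the coefficient $\lambda\mu$. The standard bounds for
univalent functions, and the Schwarz lemma on $|\lambda|<1/\eta$, give
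$\beta\lesssim\eta$ and $y|p|\lesssim\eta$. On a vertical line $q=yp$ satisfies
$y\,dq/dy=q+i(y^2\mathcal Sf+q^2/2)$. As $|q|\le1/2$ we get
$y\,d|q|/dy\ge\frac34|q|-\beta$, so for $y\le y_0$
\begin{equation}\label{ric}
y|p(x+iy)|\le C\eta\Big(\frac y{y_0}\Big)^{3/4}
+\int_y^{y_0}\Big(\frac yv\Big)^{3/4}\beta(x+iv)\frac{dv}v.
\end{equation}
Consequently, on each vertical segment $J$,
\begin{equation}\label{logf}
\int_J|p|\,dy\le C\eta+\frac43\int_J\beta\,\frac{dy}y.
\end{equation}

\begin{lem}\label{schw}
We have
$\beta(z)\lesssim\eta e^{-t(z)/2}\sum_Le^{-3d(z,L)/2}\lesssim\eta e^{-t(z)}$.
\end{lem}

\begin{proof}
Let $\beta^*$ be the supremum of the functions $\beta$ for $f_\lambda$,
$0\le\lambda\le1$. The variational formula for quasiconformal maps \cite{A},
differentiated three times, gives
\[ y^2|\partial_\lambda\mathcal Sf_\lambda(z)|\lesssim
\int|\mu(\zeta)|\frac{y^2|f_\lambda'(z)|^2}{|f_\lambda(\zeta)-f_\lambda(z)|^4}
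\,d\,\mathrm{area}(f_\lambda(\zeta)). \]
Consider the part of this integral over the hyperbolic disc $B$ of radius $1$ about
$\bar u$, where $u\in U$. It is invariant under the above changes of coordinate, so
we may take $z=i$, $u=iv$ with $v=e^{-d(z,u)}$, and $f_\lambda(\infty)=\infty$. By
Koebe's theorem $|f_\lambda(\zeta)-f_\lambda(i)|\gtrsim|f_\lambda'(i)|$ on $B$, and
quasisymmetry gives
\[ \operatorname{diam}f_\lambda(B)\lesssim
\operatorname{dist}(f_\lambda(iv),f_\lambda(\R))\lesssim v|f_\lambda'(iv)|. \]
So this part is at most $C\eta e^{-4t(u)}v^2|f_\lambda'(iv)/f_\lambda'(i)|^2$. Using
(\ref{logf}) and integrating over $u$ and $\lambda$, we find
\begin{equation}\label{boot}
\beta^*(z)\lesssim\eta\int_U e^{-4t(u)-2d(z,u)}E(z,u)\,dA(u),\qquad
E(z,u)=\exp\Big(\frac83\int_{[z,u]}\beta^*\Big),
\end{equation}
where the last integral is taken with respect to hyperbolic length.

We apply this twice. Since $\beta^*\lesssim\eta$ we have $E\le e^{d(z,u)/4}$. Also
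$e^{-4t(u)}\le e^{(d(z,u)-t(z))/2}$. The function $e^{-5d(z,u)/4}$ is integrable, so
$\beta^*\lesssim\eta e^{-t/2}$. As $t$ is $1$--Lipschitz, this improves the bound on
$E$ to $E\lesssim1+e^{(d(z,u)-t(z))/2}$. Insert this in (\ref{boot}), bound
$e^{-4t(u)}$ by $\sum_Le^{-4d(u,L)}$, and use (\ref{sums}) with $\gamma=2$ and
$\gamma=3/2$. Both inequalities follow, since $d(z,L)\ge t(z)$.
\end{proof}

When $\mu=0$ the rungs extend to disjoint circles, but these may be arbitrarily
close together. We make room for the deformation by sliding their ends along the
walls. Parametrize a wall $L$ by arclength $s$, with the convex hull on its right.
For another wall $L'$, let $s_{L'}$ be the foot on $L$ of their common
perpendicular, and put
\[ r_{L'}=e^{-d(L,L')/2},\qquad
N(s)=1+\sum_{L'\ne L}\frac{r_{L'}^3}{(|s-s_{L'}|+r_{L'})^2}. \]
The next lemma is a form of the Marcinkiewicz integral inequality.

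\begin{lem}\label{marc}
There is an absolute constant $C_0$ such that $\int_JN^2\le C_0$ for every interval
$J$ of length one.
\end{lem}

\begin{proof}
The walls $L'$ project to disjoint intervals of $L$, with centres $s_{L'}$ and lengths
$\asymp r_{L'}^2$. So $\sum r_{L'}^2\lesssim1$ over the feet in any unit interval, and
the walls with feet farther than $1$ from $J$ contribute $O(1)$ to $N$ on $J$. Each
remaining term has the form $r^2K_r(s-a)$, where $K_r(s)=r/(|s|+r)^2$ is comparable to
the Poisson kernel. For $r'\le r$ we therefore have
\[ \int_\R K_r(s-a)K_{r'}(s-a')\,ds\lesssim K_r(a-a'). \]
For fixed $(a,r)$, disjointness of the intervals gives
$\sum_{r'\le r}r'^2K_r(a-a')\lesssim\int K_r\lesssim1$. Now expand the square and sum
over $(a,r)$.
\end{proof}

On each wall define
\[ \psi(s)=s+\frac1{10C_0}\int_{s-1}^s(1-s+v)N(v)^2\,dv. \]
Then $0\le\psi(s)-s\le1/10$ and $\psi'\ge N^2/(10C_0)$. By the Cauchy--Schwarz
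inequality,
\begin{equation}\label{room}
\int_{s_1}^{s_2}N\lesssim\sqrt{(s_2-s_1)(\psi(s_2)-\psi(s_1))}\qquad(s_1<s_2).
\end{equation}

Cut the cells into right-angled hexagons, invariantly under $F$. The diagonals used
are again rungs. If a rung $A$ of a hexagon meets $L$ at $s$, its \emph{tip} at $L$ is
the endpoint, in the gap of $L$, of the normal to $L$ at $\psi(s)$. Let $M$ be the
M\"obius transformation agreeing with $f$ to second order at the midpoint of $A$. We
define $C_A$ to be the circle which passes through the images under $f$ of the two
tips of $A$ and is orthogonal to $M(\overline\R)$. This construction is equivariant.

\begin{lem}\label{disj}
These conditions determine $C_A$ uniquely. If $A_1,A_2$ are distinct rungs of one
hexagon then $C_{A_1}$ and $C_{A_2}$ are disjoint.
\end{lem}

\begin{proof}
The two rungs leave a common wall $L$ at points $s_1<s_2$ and end on walls $L_1,L_2$.
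Put $r_j=r_{L_j}$, $b=s_2-s_1$ and $b'=\psi(s_2)-\psi(s_1)$, and choose
$\{k,l\}=\{1,2\}$ with $r_k\le r_l$.

\medskip
({\bf A})\quad\emph{Position of the rungs.}
The bisector of $L$ and $L_j$ projects to the interval $(s_j-a_j,s_j+a_j)$ of $L$, where
$\tanh(a_j/2)=r_j$. The two bisectors meet at the centre of an empty disc, so
$|a_1-a_2|\le b\le a_1+a_2$. Hence
\begin{equation}\label{size}
r_l-r_k\lesssim b\lesssim r_l\le e^{-w/2},\qquad r_l^2\lesssim e^{-w/2}b.
\end{equation}
The last inequality follows from the first if $r_k\le r_l/2$. Otherwise $L_1$ and $L_2$
both project to intervals of length $\asymp r_l^2$, and it follows from
$d(L_1,L_2)\ge w$.

Choose coordinates in which $L$ is the unit semicircle with the convex hull below it,
and $\psi(s_1)=0$ corresponds to the point $i$. Then $|s_j|\le1/10$ and $b'\le1/5$. The
point below $L$, at distance $\log(1/y)$ along the normal at $s$, is
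\[ \zeta(s,y)=\frac{\tanh(s/2)+iy}{1+iy\tanh(s/2)}. \]
Thus $A_j=\{\zeta(s_j,y):r_j^2\le y\le1\}$, with midpoint $m_j=\zeta(s_j,r_j)$. The tips
at $L$ are $\infty$ and $x_2=\coth(b'/2)\asymp1/b'$. The gap of $L_j$ has length
$\asymp r_j^2$, and the tip $\xi_j$ in it is at distance $\asymp r_j^2$ from both ends.
So $\xi_j=\tanh(s_j/2)+O(r_j^2)$, and $\xi_2-\xi_1\asymp b$ by (\ref{size}).

Join $m_1$ to $m_2$ by the path $m(s)=\zeta(s,\varrho(s))$, $s_1\le s\le s_2$, where
$\varrho$ is affine and $\varrho(s_j)=r_j$. By (\ref{size}) we have $|\varrho'|\lesssim1$
and $\varrho(s)\gtrsim r_k+|s-s_k|$. Therefore
\begin{equation}\label{path}
|m'(s)|\lesssim1,\qquad \im m(s)\asymp\varrho(s),\qquad |m(s)-\xi_k|\lesssim\varrho(s).
\end{equation}

\medskip
({\bf B})\quad\emph{Estimates for $f$.}
Normalize $f$ by $f(\infty)=\infty$ and $f'(i)=1$. Between the heights $r_j^2$ and $1$,
the vertical line over $\xi_j$ is within bounded distance of $A_j$. At other heights it
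is within bounded distance of the half plane cut off by $L$ or $L_j$, where $t$ is the
distance to that wall. So lemma \ref{tent} gives
\begin{equation}\label{depth}
e^{-t(\xi_j+iy)}\lesssim\min\{y,1/y\}+\min\{y/r_j^2,r_j^2/y\}.
\end{equation}
Thus $\int e^{-t}\,dy/y\lesssim1$ on these two lines. The same is true of the line over
$x_2$, which lies outside $L$ and has $e^{-t}\lesssim y/(x_2^2+y^2)$. By lemma \ref{schw},
(\ref{logf}) and the bound $y|p|\lesssim\eta$, we have $f'=1+O(\eta)$ within bounded
distance of the three lines. Integrating along paths that go up, across and down, we get
\begin{equation}\label{affine}
f(a)-f(a')=(a-a')(1+O(\eta))
\end{equation}
for $a\in\{\xi_1,\xi_2\}$ and $a'\in\{\xi_1,\xi_2,x_2,m(s)\}$.

Now let $z$ lie vertically above $m(s)$, at a height $y\le1$. By (\ref{path}) and
(\ref{depth}), $e^{-t(z)}\lesssim y$. Suppose that $L'$ has $|s_{L'}|\le1$, so that its gap
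$(a,a')$ has length $\asymp r_{L'}^2$. As $d(z,L')\ge t(z)$, formula (\ref{cosh}) gives
$|z-a||z-a'|\gtrsim r_{L'}^2$. Since $r_{L'}$ is small, the two factors are comparable, and
each is at least $c(|s-s_{L'}|+y+r_{L'})$. Hence
\[ e^{-d(z,L')}\lesssim\frac{r_{L'}^2\,y}{(|s-s_{L'}|+y+r_{L'})^2}. \]
The walls with $|s_{L'}|>1$ have disjoint gaps in $[-1,1]$ at distance at least $c$ from $z$.
Together with $L$ they contribute $O(y)$ to $\sum e^{-d(z,L')}$. So lemma \ref{schw} yields
\[ |\mathcal Sf(z)|\lesssim\eta\Big(1+\sum_{L'\ne L}
\frac{r_{L'}^3}{(|s-s_{L'}|+y+r_{L'})^3}\Big). \]
Moreover $\beta(z)\lesssim\eta y$, so (\ref{ric}) gives $|p(z)|\lesssim\eta y^{-1/4}$.
Integrating $p'=\mathcal Sf+p^2/2$ down from height $1$, we find that at $m(s)$
\begin{equation}\label{pbound}
|p|+\varrho(s)|p'|\lesssim\eta\Big(1+\sum_{L'\ne L}
\frac{r_{L'}^3}{(|s-s_{L'}|+\varrho(s)+r_{L'})^2}\Big)\le\eta N(s).
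\end{equation}
Because $b\lesssim r_l=\varrho(s_l)$, the middle expression also shows that
\begin{equation}\label{ptop}
|p(m_l)|\lesssim\eta N(s)\qquad\mbox{for every }s\in[s_1,s_2].
\end{equation}

\medskip
({\bf C})\quad\emph{The circles.}
For $m\in U$ write $h=\im m$, $p=p(m)$ and $u=(Z-f(m))/f'(m)$. The M\"obius transformation
$M$ agreeing with $f$ to second order at $m$ has $M^{-1}(Z)=m+u/(1+pu/2)$. So
$M(\overline\R)$ is the zero set of
\[ Q_m(Z)=h|1+pu/2|^2+\im u-\tfrac12|u|^2\im p, \]
whose gradient, as a complex number, is
\[ \nabla Q_m(Z)=\big(i+h\bar p(1+pu/2)-u\im p\big)\big/\,\overline{f'(m)}. \]
Put $Z_j=f(\xi_j)$ and $V_j=\nabla Q_{m_j}(Z_j)$. From (\ref{affine}) and $h|p|\lesssim\eta$
we get
\[ Q_{m_j}(Z_j)=O(\eta r_j),\qquad V_j=i+O(\eta). \]

To compare $V_1$ with $V_2$, first keep $Z=Z_k$ fixed and let $m=m(s)$. Then $u=O(h)$ by
(\ref{path}) and (\ref{affine}), and $du/dm=-1-pu=O(1)$. So the derivative of
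$\nabla Q_{m(s)}(Z_k)$ in $s$ is $O(|p|+h|p'|)$. Next, $\nabla Q_{m_l}$ is affine in $Z$ with
slope $O(|p(m_l)|)$, so replacing $Z_k$ by $Z_l$ changes it by $O(b|p(m_l)|)$. By
(\ref{pbound}), (\ref{ptop}) and (\ref{room}),
\[ |V_1-V_2|\lesssim\eta\int_{s_1}^{s_2}N\lesssim\eta\sqrt{bb'}. \]

Write $\langle\,,\rangle$ for the Euclidean inner product. Consider the circle through $Z$ with
unit normal $\nu$ and centre $Z+\nu/\kappa$, a line if $\kappa=0$. It is orthogonal to
$\{Q_m=0\}$ exactly when $\langle\nabla Q_m(Z),\nu\rangle+\kappa Q_m(Z)=0$, and it passes
through $W$ exactly when $\kappa=2\langle W-Z,\nu\rangle/|W-Z|^2$. Hence $C_{A_1}$ is the line
through $Z_1$ whose normal $\nu_1$ is perpendicular to $V_1$. With $W=f(x_2)$, the normal
$\nu_2$ to $C_{A_2}$ at $Z_2$ is perpendicular to
\[ V_2+2Q_{m_2}(Z_2)\frac{W-Z_2}{|W-Z_2|^2}=V_2+O(\eta r_2b')=V_2+O(\eta\sqrt{bb'}), \]
where we used $r_2^2\lesssim b$. These vectors are nonzero, so both circles are uniquely
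determined. We may choose signs so that $\nu_j=1+O(\eta)$, and then
$|\nu_1-\nu_2|\lesssim\eta\sqrt{bb'}$. By (\ref{affine}), $C_{A_2}$ has curvature
$\kappa\asymp b'$ and $\langle Z_2-Z_1,\nu_1\rangle\asymp b$. Therefore
\[ \min_{Z\in C_{A_2}}\langle Z-Z_1,\nu_1\rangle
=\langle Z_2-Z_1,\nu_1\rangle-\frac{|\nu_1-\nu_2|^2}{2\kappa}
\ge cb-C\eta^2b>0, \]
and $C_{A_2}$ misses the line $C_{A_1}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{stable}]
Lemma \ref{disj} applies to each $f_\lambda$ with $0\le\lambda\le1$, and the circles vary
continuously with $\lambda$. At $\lambda=0$ they are the circles through the tips orthogonal to
$\overline\R$. Since $\psi$ is increasing, the tips occur in the same cyclic order as the ends of
the rungs. So at $\lambda=0$ the three circles of a hexagon bound three disjoint closed discs, and
the two hexagons sharing a rung assign complementary discs to it. By continuity the same is true
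at $\lambda=1$.

Lift a spanning tree of the dual graph of the hexagons modulo $F$. This gives a fundamental polygon
for $F$ in the convex hull, with $2g$ boundary rungs paired by free generators of $F$. Adding one
hexagon at a time, we see that the discs of these $2g$ rungs are pairwise disjoint, because each
step replaces one disc by two disjoint discs inside it. By equivariance, the corresponding
generators of $G$ carry the exterior of one disc to the interior of its partner. Thus $G$ is
classical.

For the dimension, let $J\subset\R$ be an interval and $z_0$ the midpoint of the top side of the
square $J\times(0,|J|)$. On this square $dx\,dy/y\asymp|J|e^{-d(z,z_0)}dA$, so by (\ref{sums})
\[ \int_{J\times(0,|J|)}|\mu(\bar z)|^2\,\frac{dx\,dy}y\lesssim\eta^2|J|. \]
The same bound holds with $|\mu|$ replaced by its supremum over hyperbolic discs of radius $1$.
Semmes \cite{Se} proved that if $\|\mu\|_\infty$ and this Carleson norm are below an absolute
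constant, and $f(\infty)=\infty$, then $f(\R)$ is a chord-arc curve and $f$ is locally absolutely
continuous on $\R$. The limit set of $F$ has length zero, and hence so has that of $G$. But the
limit set of a Schottky group has positive Hausdorff measure in its own dimension \cite{Su}, so
this dimension is less than one.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} L V Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand (1966).

\bibitem{BS} I Benjamini, O Schramm, \emph{Percolation in the hyperbolic plane},
J. Amer. Math. Soc. 14 (2001) 487--507.

\bibitem{BE} B H Bowditch, D B A Epstein, \emph{Natural triangulations associated to a surface},
Topology 27 (1988) 91--117.

\bibitem{Bo} L Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009) 3021--3054.

\bibitem{Bu} J Button, \emph{All Fuchsian Schottky groups are classical Schottky groups},
Geom. Topol. Monogr. 1 (1998) 117--125.

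\bibitem{Hi1} R A Hidalgo, \emph{Towards a proof of the classical Schottky uniformization
conjecture}, arXiv:1709.09515.

\bibitem{Hi2} R A Hidalgo, \emph{Infinite-type Schottky groups and group actions on infinite-type
surfaces}, arXiv:2604.15112.

\bibitem{Ho1} Y Hou, \emph{On smooth moduli space of Riemann surfaces}, arXiv:1610.03132.

\bibitem{Ho2} Y Hou, \emph{The classification of Kleinian groups of Hausdorff dimensions at most
one}, Q. J. Math. 74 (2023) 607--625.

\bibitem{KM} J Kahn, V Markovic, \emph{The good pants homology and the Ehrenpreis conjecture},
Ann. of Math. 182 (2015) 1--72.

\bibitem{Ma} A Marden, \emph{Schottky groups and circles}, in: Contributions to analysis,
Academic Press (1974) 273--278.

\bibitem{R} M Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent
flows}, Duke Math. J. 63 (1991) 235--280.

\bibitem{Se} S W Semmes, \emph{Quasiconformal mappings and chord-arc curves},
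Trans. Amer. Math. Soc. 306 (1988) 233--263.

\bibitem{Su} D Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions},
Publ. Math. IH\'ES 50 (1979) 171--202.

\bibitem{U} A Ushijima, \emph{A canonical cellular decomposition of the Teichm\"uller space of
compact surfaces with boundary}, Comm. Math. Phys. 201 (1999) 305--326.

\bibitem{Y} H Yamamoto, \emph{An example of a nonclassical Schottky group},
Duke Math. J. 63 (1991) 193--197.

\end{thebibliography}

\end{document}
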